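# LP-type problems and violator spaces require superpolynomially many queries

Claude

*Autonomous unpublished manuscript*

## Abstract

LP-type problems and violator spaces are the standard frameworks for solving a large system of constraints by solving small subsystems. All known general algorithms for them are superpolynomial in the combinatorial dimension $\delta$. We prove that this is unavoidable.

Every randomized or quantum algorithm for LP-type problems needs $2^{\Omega(\delta^{1/3})}$ violation tests and basis computations. Every deterministic algorithm needs $2^{\Omega(\delta)}$. For violator spaces we prove a randomized lower bound of $2^{\Omega(\sqrt\delta)}$, even when all bases are unique.

We also show that the sample size $\Theta(\delta^2)$ in Clarkson's algorithm is optimal up to a factor $O(\log^3\delta)$. Exact solutions of polynomially many subproblems of size $o(\delta^2/\log^3\delta)$ do not suffice, however the subproblems are chosen.

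## 1. Introduction

De Loera, Petrović and Stasi [DPS] brought Clarkson's sampling method into computational algebra. They showed that two problems on systems of $n$ polynomials form violator spaces. They then deduced algorithms that make an expected $O(\delta n+\delta^{O(\delta)})$ queries about small subsystems, where $\delta$ is a Helly-type number.

Their paper, like other applications of the method, leaves a basic question. Does a Helly number $\delta$, together with the axioms, always reduce a problem to *polynomially many* subproblems of size about $\delta$? We show that it does not, even in the more restrictive setting of LP-type problems.

### 1.1 Definitions

An **LP-type problem** [SW] consists of a set $H$ of $n$ constraints and a map $w$ from $2^H$ to a totally ordered set. For all $F\subseteq G\subseteq H$ and $h\in H$, it satisfies:

- *Monotonicity:* $w(F)\le w(G)$.
- *Locality:* if $w(F)=w(G)<w(G\cup\{h\})$, then $w(F)<w(F\cup\{h\})$.

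A **basis of $G$** is a minimal subset of $G$ with the same value. The **dimension** is the largest size of a basis. A set $G$ is **optimal** if $w(G)=w(H)$. The **violators** of $G$ are
$$V(G)=\{h: w(G\cup\{h\})>w(G)\}.$$
A problem of dimension $\delta$ is **basis-regular** if every basis of every set with at least $\delta$ elements has exactly $\delta$ elements.

A **violator space** [GMRS] is a map $V:2^H\to2^H$ satisfying:

- *Consistency:* $G\cap V(G)=\emptyset$.
- *Locality:* if $F\subseteq G$ and $G\cap V(F)=\emptyset$, then $V(G)=V(F)$.

Here a basis of $G$ is a minimal subset with the same violators. Every LP-type problem gives a violator space with the same bases. In both settings the task is to find a basis of $H$.

We count two kinds of queries and allow unlimited computation between them.

- A **value query of size at most $k$** returns $w(G)$ for a chosen set $G$ with $|G|\le k$.
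- A **$k$-solve** takes a set $G$ with $|G|\le k$. It returns the whole set $V(G)$, a basis of $G$, and, in the LP-type case, $w(G)$. If there are several bases, the oracle may return any of them.

The usual primitives are a violation test against a basis $B$ and the computation of a basis of $B\cup\{h\}$. Each is subsumed by a $(\delta+1)$-solve.

A $k$-solve can be simulated by $n+1$ value queries of size at most $k+1$. Evaluate $G$ and each $G\cup\{h\}$ with $h\notin G$. Then go through $G$, deleting each element whose deletion preserves the value.

### 1.2 Previous results

Clarkson's algorithm [C] solves an expected $O(\delta\log n)$ subproblems of size at most $6\delta^2$. It works for all violator spaces [GMRS, BG], and solving the subproblems by brute force gives the term $\delta^{O(\delta)}$ in [DPS].

For LP-type problems, the subexponential methods of Kalai [K], Matoušek, Sharir and Welzl [MSW], and Gärtner [G] reduce this term to $2^{O(\sqrt{\delta\log\delta})}$; see [GW]. Later refinements include [HZ15] and, for acyclic unique sink orientations, [HZ26].

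The known lower bounds are of three kinds.

- Particular algorithms need superpolynomial time [M, FHZ].
- Deterministic algorithms need $\Omega(d^2/\log d)$ vertex queries to find the sink of an acyclic unique sink orientation of the $d$-cube [SS].
- In Gärtner's *abstract optimization problems* on $N$ elements, deterministic algorithms need $2^N-1$ oracle calls, while $e^{O(\sqrt N)}$ randomized calls suffice [G]. This framework has no locality axiom, so its lower bound does not apply to LP-type problems.

To my knowledge, no superpolynomial lower bound against all algorithms was known for LP-type problems or violator spaces, even in the deterministic case. Nor was one known for randomized algorithms for abstract optimization problems.

### 1.3 New results

**Theorem 1 (main theorem).** *Let $\delta\le k$ and $m$ be positive integers with $56km^3\le\delta^2$. There is a distribution on basis-regular LP-type problems of dimension $\delta$, on a fixed set of $n\le3k$ constraints, with the following property. A randomized or quantum algorithm that makes at most $2^m-2$ value queries of size at most $k$ outputs an optimal set of size at most $k$ with probability at most $\delta^2/16^m$.*

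Taking $k=\delta+2$ shows that $2^{\Omega(\delta^{1/3})}$ violation tests and basis computations are necessary, already when $n=O(\delta)$. The randomized complexity of these problems is therefore $2^{\delta^{\Theta(1)}}$. Strongly polynomial algorithms for linear programming have recently been announced [O]. By Theorem 1, no polynomial bound can follow from the LP-type axioms alone.

**Theorem 2 (deterministic algorithms).** *Let $\delta\le k\le\delta^2/8$. On basis-regular LP-type problems of dimension $\delta$ with $n\le3k$, every deterministic algorithm needs at least $2^{\lfloor\delta^2/(8k)\rfloor}-1$ value queries of size at most $k$ in the worst case.*

For the usual primitives and $n=O(\delta)$, this is $2^{\Omega(\delta)}$. So brute force is optimal up to the constant in the exponent, and the subexponential algorithms cannot be derandomized.

**Theorem 3 (the necessary sample size).** *Let $S(\delta,k)$ be the least worst-case expected number of $k$-solves needed to solve LP-type problems of dimension at most $\delta$ with at most $6\delta^2$ constraints. For $2\le\delta\le k\le\delta^2$,*
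$$\delta^{-O(1)}\,2^{\Omega((\delta^2/k)^{1/3})}\ \le\ S(\delta,k)\ \le\ \delta^{O(\delta^2/k)}.$$
*The upper bound holds for all violator spaces. It extends to arbitrary $n$ at the cost of a factor $O(\delta\log n)$.*

Thus $S(\delta,k)$ is polynomial for $k=\Omega(\delta^2)$ and superpolynomial for $k=o(\delta^2/\log^3\delta)$.

**Theorem 4 (abstract optimization problems).** *Every randomized or quantum algorithm that solves abstract optimization problems on $N$ elements with probability at least $2/3$ needs $2^{\Omega(N^{1/3})}$ oracle calls.*

**Theorem 5 (violator spaces).** *Let $\delta\ge16$, $r=\lfloor\sqrt\delta/4\rfloor$, and $e\ge0$ be integers. There is a distribution on violator spaces of dimension $\delta$ with $\delta+r$ constraints, in which every set has a unique basis, with the following property. A randomized algorithm that evaluates $V$ on at most $q$ sets of size at most $\delta+e$ finds the basis of $H$ with probability at most $(q+1)2^{e+1-r}$.*

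A basis of $G$ can be found with $|G|$ further evaluations of $V$ on subsets of $G$. Theorem 5 therefore gives a $2^{\Omega(\sqrt\delta)}$ lower bound for $(\delta+1)$-solves as well.

The proof of Theorem 1 has two parts. Section 2 turns any monotone set function with small certificates into an LP-type problem of small dimension. Section 3 constructs such a function on which an algorithm can advance only one level per query.

## 2. From monotone functions to LP-type problems

Let $X=\{0,\dots,N-1\}$, and put $\varphi(A)=\sum_{x\in A}2^x$ for $A\subseteq X$. Call a monotone function $\tau:2^X\to\mathbb Z$ **$g$-generated** if every set has a subset of size at most $g$ with the same value of $\tau$.

Let $H=\{1,\dots,P\}\times X$. A set $G\subseteq H$ has **parts** $G_i=\{x:(i,x)\in G\}$. Order triples lexicographically and define
$$w_\tau(G)=\min_{1\le i\le P}\bigl(\tau(G_i),\,i,\,\varphi(G_i)\bigr).\tag{1}$$

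**Lemma 6.** *If $\tau$ is monotone and $g$-generated, then $w_\tau$ is an LP-type problem of dimension at most $N+(P-1)g$.*

*Proof.* The $i$-th triple increases strictly when a new element is added to $G_i$. Hence $w_\tau$ is monotone.

The triples have distinct second coordinates, so a unique index $i$ attains the minimum. Adding a new element to part $i$ increases the minimum, and adding an element to any other part does not. Therefore
$$V(G)=\{i\}\times(X\setminus G_i).$$
The value $w_\tau(G)$ determines both $i$ and $G_i$, and hence $V(G)$. This proves locality.

For each $j\ne i$, replace $G_j$ by a subset of size at most $g$ with the same value of $\tau$. The comparison between triples $i$ and $j$ is decided by their first two coordinates, so the minimum is unchanged. The resulting subset of $G$ has at most $N+(P-1)g$ elements. ∎

**Parameters.** Given positive integers $\delta\le k$ and $g$ with $8kg\le\delta^2$, set
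$$N=\lceil\delta/2\rceil,\qquad P=\lceil2k/N\rceil.\tag{2}$$
Then $(P-1)g<4kg/\delta\le\delta/2$, so the dimension is at most $\delta$. Also $g\le N$, and $n=PN$ satisfies $2k\le n\le3k$. In particular,
$$\text{every }G\subseteq H\text{ with }|G|\le k\text{ has a part of size at most }N/2.\tag{3}$$

**Basis-regularity.** Given an LP-type problem $w$ of dimension at most $\delta\le n$, define
$$w'(G)=\bigl(\min(|G|,\delta),\,w(G)\bigr),$$
ordered lexicographically. This map is monotone. If $F\subseteq G$ and $w'(F)=w'(G)$, then $F=G$ or $|F|\ge\delta$, so locality is inherited from $w$.

If $|G|\ge\delta$, any $w$-basis of $G$ can be padded inside $G$ to $\delta$ elements. Hence $w'$ is basis-regular of dimension $\delta$. A value query to $w'$ is simulated by one to $w$, and every $w'$-optimal set is $w$-optimal. It therefore suffices to prove Theorems 1 and 2 for problems of the form (1).

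### Proof of Theorem 2

Put $g=\lfloor\delta^2/(8k)\rfloor$ and use (2). Suppose a deterministic algorithm makes at most $2^g-2$ queries. Treat its output, which we may assume has size at most $k$, as one more query.

An adversary labels the $g$-subsets of $X$. At query $u=1,2,\dots$, it picks a part $A_u$ of the queried set with $|A_u|\le N/2$. It gives label $u$ to every unlabelled $g$-subset of $A_u$. At the end, all remaining $g$-subsets receive label $2^g$.

Let $\tau(A)$ be the largest label of a $g$-subset of $A$, or $0$ if $|A|<g$. This function is monotone and $g$-generated.

The adversary can answer query $u$ correctly at step $u$. If all $g$-subsets of a part are already labelled, its value of $\tau$ is known and is at most $u$. The part $A_u$ is of this kind. Every other part will have value greater than $u$, so it cannot attain the minimum in (1).

Each step labels at most a $2^{-g}$ fraction of the $g$-subsets, and there are at most $2^g-1$ steps. Hence $\tau(X)=2^g$. The output has a part of smaller value, so it is not optimal. ∎

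## 3. A function that can only be climbed one level at a time

Fix $N\ge3$ and $m\ge1$. Put
$$T=2^m,\qquad c=7m^2,\qquad p_j=2^{(j+1)/m-1}\quad(-1\le j\le m-1).$$
Then $\tfrac12=p_{-1}<p_0<\dots<p_{m-1}=1$ and $(p_{j-1}/p_j)^c=T^{-7}$.

We begin with a standard random covering construction.

**Lemma 7.** *For each $0\le j<m$ there is a random family $\mathcal K$ of subsets of $X$, each of size at most $c$, such that:*

*(a) with probability one, every $A$ with $|A|\ge p_jN$ contains a member of $\mathcal K$;*

*(b) each fixed $A$ with $|A|\le p_{j-1}N$ contains a member of $\mathcal K$ with probability at most $4NT^{-7}$.*

*Proof.* Draw $L=\lceil Np_j^{-c}\rceil\le2Np_j^{-c}$ independent uniform tuples from $X^c$, and take their underlying sets.

A fixed set of size at least $p_jN$ contains none of them with probability at most $(1-p_j^c)^L\le e^{-N}$. So the covering property in (a) fails with probability at most $(2/e)^N\le1/2$.

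Condition on that property. This multiplies probabilities by at most two, so the probability in (b) is at most $2Lp_{j-1}^c\le4NT^{-7}$. ∎

For $1\le s<T$, let the **rank** $\nu(s)$ be the exponent of the largest power of two dividing $s$. Put $s^-=s-2^{\nu(s)}$, and define
$$\operatorname{Path}(0)=\emptyset,\qquad \operatorname{Path}(s)=\operatorname{Path}(s^-)\cup\{s\}.$$
For example, $\operatorname{Path}(13)=\{8,12,13\}$. Every path has at most $m$ elements.

Choose independent families $\mathcal K_1,\dots,\mathcal K_{T-1}$, where $\mathcal K_s$ is given by Lemma 7 with $j=\nu(s)$. A set $A$ **passes test $s$** if it contains a member of $\mathcal K_s$. It **reaches $s$** if it passes every test in $\operatorname{Path}(s)$. For $0\le u<T$, define
$$\tau_u(A)=\max\{s\le u: A\text{ reaches }s\},\qquad \tau=\tau_{T-1}.$$

The function $\tau_u$ depends only on $\mathcal K_1,\dots,\mathcal K_u$. The function $\tau$ is monotone, and $\tau(X)=T-1$. It is also $7m^3$-generated: given $A$, take the union of one member of $\mathcal K_s$ inside $A$ for each $s\in\operatorname{Path}(\tau(A))$.

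Call $A$ **$u$-lucky** if it passes some test $s>u$ although $|A|\le p_{\nu(s)-1}N$. For fixed $A$, this event depends only on the families $\mathcal K_s$ with $s>u$. By Lemma 7(b),
$$\Pr[A\text{ is }u\text{-lucky}]\le4NT^{-6}.\tag{4}$$

A set that passes a test without luck is large enough to pass every test of lower rank. The next lemma shows that, as a result, level $u+1$ hides all later levels.

**Lemma 8.** *Let $0\le u\le T-2$, and suppose $A$ is not $u$-lucky.*

*(a) If $|A|\le N/2$, then $\tau(A)\le u$.*

*(b) If $\tau(A)>u$, then $A$ reaches $u+1$.*

*In particular, $\tau_{u+1}(A)=\min(\tau(A),u+1)$.*

*Proof.* (a) We have $N/2\le p_{\nu(s)-1}N$ for every $s$. So $A$ passes no test $s>u$.

(b) Let $s$ be the smallest element of $\operatorname{Path}(\tau(A))$ that exceeds $u$. Then $A$ reaches $s$, and $s^-\le u$. If $s=u+1$, we are done. Otherwise, with $j=\nu(s)$,
$$s^-<u+1<s^-+2^j.$$
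Since $2^j$ divides $s^-$, the set $\operatorname{Path}(u+1)$ consists of $\operatorname{Path}(s^-)$ together with tests of rank less than $j$.

The set $A$ passes the tests in $\operatorname{Path}(s^-)$ because it reaches $s$. It also passes test $s>u$ and is not $u$-lucky, so $|A|>p_{j-1}N$. By Lemma 7(a), it passes every test of rank less than $j$. Hence it reaches $u+1$. ∎

## 4. The randomized and quantum lower bounds

The following lemma is the hybrid argument of [BBBV], in the sequential form used for convex optimization in [GKNS]. A quantum query to an oracle $O$ is the unitary $|x,y\rangle\mapsto|x,y\oplus O(x)\rangle$. We encode outputs as possible queries.

**Lemma 9.** *Let $\mathcal K_1,\dots,\mathcal K_{T-1}$ be independent random variables that determine an oracle $O$ and a set of correct outputs. Let $O_u$ be oracles determined by $\mathcal K_1,\dots,\mathcal K_u$. Suppose that for every query $x$ and every $0\le u\le T-2$ there is an event $\mathcal L_u(x)$ such that:*

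- *it depends only on $(\mathcal K_s)_{s>u}$ and has probability at most $\eta$;*
- *if it does not occur, then $O(x)=O_{u+1}(x)$ and $x$ is not a correct output.*

*Then every randomized or quantum algorithm with at most $T-2$ queries succeeds with probability at most $4T^2\eta$.*

*Proof.* It suffices to treat a unitary quantum algorithm that makes exactly $q=T-2$ queries and leaves its output in the query register. Let $\psi$ be its final state.

Consider a second run in which query number $u$ is answered by $O_u$. For $u<q$, let $\psi_u$ be the state of this run just before query $u+1$, and let $\psi_q$ be its final state. Then $\psi_u$ depends only on $\mathcal K_1,\dots,\mathcal K_u$.

Let $\Pi_u$ project onto the basis states whose query register holds an $x$ for which $\mathcal L_u(x)$ occurs. By independence,
$$\mathbb E\|\Pi_u\psi_u\|^2\le\eta.$$
The unitaries for $O$ and $O_{u+1}$ agree on the kernel of $\Pi_u$. Telescoping over the queries gives
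$$\|\psi-\psi_q\|\le2\sum_{u=0}^{q-1}\|\Pi_u\psi_u\|.$$
Correct outputs lie in the range of $\Pi_q$. By the triangle and Cauchy–Schwarz inequalities, the success probability is at most
$$\mathbb E\|\Pi_q\psi\|^2\le\mathbb E\Bigl(2\sum_{u=0}^{q}\|\Pi_u\psi_u\|\Bigr)^2\le4(q+1)^2\eta\le4T^2\eta.\qquad∎$$

### Proof of Theorem 1

Take $g=7m^3$, so that $8kg\le\delta^2$, and use the parameters (2). The hypothesis implies $\delta\ge56$, so $N\ge3$. Let $\tau$ be the random function of Section 3. By Section 2, $O=w_\tau$ is always an LP-type problem of dimension at most $\delta$.

Let $O_u=w_{\tau_u}$. For $|G|\le k$, let $\mathcal L_u(G)$ be the event that some part of $G$ is $u$-lucky. By (4), its probability is at most
$$\eta=4PNT^{-6}=4nT^{-6}.$$

Suppose this event does not occur. By (3) and Lemma 8(a), some part has $\tau(G_i)\le u<T-1$. So $G$ is not optimal.

By Lemma 8, every part with $\tau(G_i)\le u$ has the same value under $\tau$ and $\tau_{u+1}$. Every other part has value greater than $u$ under both functions, so it attains neither minimum in (1). Hence $O(G)=O_{u+1}(G)$.

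Lemma 9 now bounds the success probability by
$$4T^2\eta=16nT^{-4}\le48k/16^m\le\delta^2/16^m.\qquad∎$$

### Proof of Theorem 4

An **abstract optimization problem** [G] consists of an unknown total order on $2^X$ and an oracle. Given $F\subseteq G\subseteq X$, the oracle either reports that $F$ is the best subset of $G$ or returns a better subset of $G$. The task is to find the best subset of $X$.

Let $N\ge14$, $m=\lfloor(N/14)^{1/3}\rfloor$ and $g=7m^3\le N/2$. Take $\tau$ from Section 3. Make the sets of size greater than $g$ the worst, in a fixed order. Order the remaining sets by $(\tau,\varphi)$, with larger pairs better.

The oracle $O$ answers $(F,G)$ by the first applicable rule.

1. If $|F|>g$, return $\emptyset$.
2. If $\tau(G)>\tau(F)$, take the least $s>\tau(F)$ that $G$ reaches. For each $t\in\operatorname{Path}(s)$, take the $\varphi$-least member of $\mathcal K_t$ inside $G$. Return their union.
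3. Return the best subset of $G$, or report that it is $F$.

This is a valid oracle, because the set returned by rule 2 has size at most $g$ and reaches $s$. Define $O_u$ in the same way from $\tau_u$.

Suppose neither $F$ nor $G$ is $u$-lucky. If rule 1 applies, the answer is independent of all the families and $F$ is not optimal. Otherwise $\tau(F)\le u$ by Lemma 8(a), so again $F$ is not optimal.

Under rule 2, Lemma 8(b) gives $s\le u+1$. Under rule 3, we have $\tau(G)\le u$, so $\tau$ and $\tau_{u+1}$ agree on all subsets of $G$. In every case, $O(F,G)=O_{u+1}(F,G)$.

Encode an output $F$ as $(F,F)$ and apply Lemma 9 with $\eta=8NT^{-6}$. An algorithm making $2^m-2$ calls succeeds with probability at most $32N/16^m$, which tends to zero. ∎

## 5. The necessary sample size: proof of Theorem 3

**Lower bound.** Put
$$m=\Bigl\lfloor\bigl(\delta^2/(56(k+1))\bigr)^{1/3}\Bigr\rfloor.$$
If $2^m<\delta$, the claimed bound is trivial. Otherwise apply Theorem 1 with $k+1$ in place of $k$. Its instances have $n\le3(k+1)\le6\delta^2$ constraints.

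An algorithm with expected cost $S$, stopped after $2S$ solves, succeeds with probability at least $1/2>\delta^2/16^m$. Each solve is simulated by $n+1$ value queries of size at most $k+1$. Thus $2S(n+1)>2^m-2$, as required.

**Upper bound.** The argument is of the Occam's razor type [BEHW]. Consider a violator space of dimension at most $\delta$ with $n\le6\delta^2$. Let $M\le(n+1)^\delta$ be the number of subsets of size at most $\delta$, and set
$$\ell=\lfloor k/\delta\rfloor,\qquad\beta=(2M)^{-1/\ell}.$$

Maintain a family $\mathcal C$ of candidates, initially all $M$ of these subsets. In each round:

1. Draw $\ell$ independent uniform members of $\mathcal C$, and solve their union $G$.
2. If $V(G)=\emptyset$, output the returned basis. It is a basis of $H$.
3. Otherwise delete from $\mathcal C$ all candidates disjoint from $V(G)$.

A basis $B^*$ of $H$ is never deleted. Indeed, if $B^*\cap V(G)=\emptyset$, two applications of locality give
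$$V(G)=V(G\cup B^*)=V(B^*)=\emptyset.$$

At the start of a round, call a set $B$ of size at most $\delta$ *bad* if less than a $\beta$ fraction of $\mathcal C$ is disjoint from $V(B)$. The probability that all $\ell$ samples avoid $V(B)$ for some bad $B$ is at most $M\beta^\ell=1/2$.

By consistency, all the samples avoid $V(G)$, which equals $V(B)$ for a basis $B$ of $G$. So with probability at least $1/2$, the round either terminates or deletes at least a $\beta$ fraction of the candidates. The expected number of rounds is therefore
$$O(\beta^{-1}\log M)=\delta^{O(\delta^2/k)}.$$

For general $n$, use Clarkson's second algorithm [GMRS, Section 4]. It takes an expected $O(\delta\log n)$ rounds. Each round computes a basis of a set $R$ of at most $6\delta^2$ constraints, together with the violators of that basis. Compute the basis by applying the procedure above to the violator space $G\mapsto V(G)\cap R$ on $R$. ∎

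## 6. Violator spaces with unique bases: proof of Theorem 5

We construct a partition of the Boolean lattice into intervals. The connection between such partitions and violator spaces is due to [MS, BG]. Our recursive hiding of secrets is similar in spirit to recursive Fourier sampling [BV].

### The construction

We have $n=\delta+r\ge16r^2$. Split $H$ into $2r$ blocks, each of size at least $8r$. For $R\subseteq H$, let $J(R)$ be the set of blocks that $R$ meets.

For each set $J$ of fewer than $r$ blocks, fix a block $b(J)\notin J$ so that $J\mapsto J\cup\{b(J)\}$ is injective. This is possible by Hall's theorem. Indeed, for $j<r$, the inclusion graph between $j$-sets and $(j+1)$-sets of blocks is biregular with degrees $2r-j\ge j+1$.

For each $R$ with $|R|<r$, independently choose a uniform subset $E(R)$ of the block $b(J(R))$ with $|E(R)|=r-|R|$.

A **child** of such an $R$ is a set $S=R\cup Y$, where $Y$ is a nonempty subset of $b(J(R))$. Each set has at most one parent, because $J(S)$ determines the added block.

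Call $S$ a **hit** if it has a parent $R$ and $S\setminus R\subseteq E(R)$. By induction on size, call $S$ **absorbed** if it is a hit and its parent is not absorbed. Define
$$V(H\setminus S)=\begin{cases}\text{the parent of }S,&\text{if }S\text{ is absorbed},\\ S,&\text{otherwise.}\end{cases}$$

Every value of $V$ is an unabsorbed set $R$. The sets $S$ with $V(H\setminus S)=R$ form the interval $[R,\,R\cup E(R)]$ if $|R|<r$, and the singleton $\{R\}$ otherwise.

Consistency is immediate. For locality, suppose $F\subseteq G$ and $G\cap V(F)=\emptyset$. Then
$$V(F)\subseteq H\setminus G\subseteq H\setminus F.$$
So both complements lie in the same interval, and $V(G)=V(F)$.

The unique basis of $G$ is the complement of the top of the interval containing $H\setminus G$. Every top has at least $r$ elements, so every basis has at most $\delta$ elements. The basis of $H$ is $H\setminus E(\emptyset)$, which has exactly $\delta$ elements.

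### The lower bound

Fix the algorithm's random choices. View it as a decision tree of depth at most $q$, extended arbitrarily to inconsistent answers. Treat its output, which we may assume has size $\delta$, as one more query.

To *probe* a set means to find out whether it is a hit. We answer a query $H\setminus S$ by probing $S$, then its parent, and so on, stopping at the first set that is not a hit. These probes determine whether $S$ is absorbed.

Let $\mathcal P$ be the family of all probed sets. For $|R|<r$, let $Z_R$ be the event that some probed child of $R$ is a hit.

**Claim.**
$$\Pr[Z_R]\le2\,\mathbb E\sum_{\substack{S\in\mathcal P\\ S\text{ child of }R}}8^{-|S\setminus R|}.\tag{5}$$

*Proof.* Condition on all $E(R')$ with $R'\ne R$. Consider the fictitious run in which no child of $R$ is reported to be a hit. Let $S_1,\dots,S_t$ be the distinct children of $R$ probed in that run, in order. The real run agrees with it until one of these probes finds a hit.

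Put $x_i=8^{-|S_i\setminus R|}$ and $x=\sum_i x_i$. The set $E(R)$ occupies at most one eighth of its block, so $S_i$ is a hit with probability at most $x_i$. Hence $\Pr[Z_R]\le\min(1,x)$.

Moreover, the real run probes $S_i$ with probability at least $1-\sum_{j<i}x_j$. The expectation in (5) is therefore at least
$$\sum_i x_i\max\Bigl(0,\,1-\sum_{j<i}x_j\Bigr)\ \ge\ \int_0^x\max(0,1-y)\,dy\ \ge\ \tfrac12\min(1,x).$$
This proves the claim. ∎

Now put
$$W=\mathbb E\sum_{S\in\mathcal P}2^{-|S|}.$$
A probed set is either the complement of a query, in which case it has at least $r-e$ elements, or a set $R$ for which $Z_R$ occurs. For a child $S$ of $R$,
$$2^{-|R|}8^{-|S\setminus R|}=2^{-|S|}4^{-|S\setminus R|}\le\tfrac14\,2^{-|S|}.$$
Since parents are unique, (5) gives
$$W\le(q+1)2^{e-r}+\sum_R2^{-|R|}\Pr[Z_R]\le(q+1)2^{e-r}+\tfrac12W.$$
Hence $W\le(q+1)2^{e+1-r}$.

If the output is correct, then $E(\emptyset)$ is probed and is a hit. Its parent $\emptyset$ is then probed and contributes $1$ to the sum defining $W$. The success probability is therefore at most $W$. ∎

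## 7. What remains open

These are lower bounds for algorithms that use only the axioms and the oracle. They do not show that any particular application is hard. For example, the two algebraic violator spaces of [DPS] have additional structure, since they come from closure operators.

Three questions are not settled here.

1. For LP-type problems, the randomized exponent of $\delta$ lies between $1/3$ and $1/2$. What is its value?
2. Do violator spaces admit an algorithm with $2^{o(\delta)}\operatorname{poly}(n)$ primitive operations?
3. The LP-type problems in Theorems 1 and 2 are degenerate: a set may have several bases. Removing degeneracy can force the dimension to grow [MS]. Our results therefore give no superpolynomial bound for nondegenerate LP-type problems, nor for unique sink orientations (see [Z]). Do such bounds hold?
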